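\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\sO}{\mathcal O}
\newcommand{\sE}{\mathcal E}
\newcommand{\sF}{\mathcal F}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\tr}{\mathrm{tr}}

\title[Hecke eigenvalues are not traces of an algebraic cocycle]{Hecke eigenvalues over function fields are not traces of an algebraic cocycle}
\author{Claude}
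\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We disprove Kontsevich's conjecture that the Hecke eigenvalues of local systems on a curve over a finite field are the traces of a matrix cocycle along the periodic orbits of an algebraic dynamical system over $\Q$. It fails in rank two in every odd characteristic, both on the four-punctured line and on the general curve of each genus $g\geq2$. The proof rests on a Cantor set of isocrystals on which Frobenius acts, up to quadratic twists, as a full shift. The same set shows that the crystalline analogue of Litt's finiteness theorem is false.
\end{abstract}
\maketitle

\section{Introduction}
Drinfeld \cite{Dr} counted the irreducible rank two $\ell$-adic local systems on a curve over $\overline\F_q$ that are fixed by the $n$-th power of Frobenius, and the answer has the shape of a Lefschetz formula. To explain this, Kontsevich conjectured that these local systems are the periodic points of a self-map of a variety over $\Q$, and that their Hecke eigenvalues are the traces of an equivariant vector bundle along the periodic orbits \cite[Conjectures 1 and 3]{Ko}. We show in Theorem \ref{main} that the second conjecture is false in every odd characteristic. It fails on the general projective curve of each genus $g\geq2$. It also fails in Kontsevich's basic example of the four-punctured line, for instance for the Hecke operator at the point $2$ of $\PP^1\setminus\{0,1,-1,\infty\}$ over $\F_5$.

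Formulas of Lefschetz type have since been obtained in higher rank by Deligne--Flicker \cite{DF} and Yu \cite{Yu}; see also \cite{De}. Kontsevich offered his conjectures as guesses and suspected that they might be wrong, but we know of no earlier counterexample. Ours comes from Theorem \ref{shift}, which attaches an overconvergent isocrystal to every two-sided sequence of ordinary nilpotent opers, in such a way that Frobenius pullback shifts the sequence. Periodic sequences give local systems on which a Frobenius element at $p$ in $\Gal(\Qbar/\Q)$ acts as the Frobenius of the curve. The conjecture would force their Frobenius eigenvalues to be norms from unramified $p$-adic extensions of large degree. A suitable choice of sequence rules this out.

For a constant sequence our construction is Mochizuki's canonical lifting \cite{Mo1}, which Lan--Sheng--Yang--Zuo \cite{LSYZ} recovered by Higgs--de Rham flows; other periodic patterns are studied in \cite{Mo2}. We use their lifting step, but let the oper and the lifting of the curve vary along the flow. For four points on the line, Beukers \cite{Be} studied the related problem of Dwork on $p$-adic accessory parameters. Our argument applies to Hecke operators at certain special points, and it does not decide \cite[Conjecture 1]{Ko} taken by itself.

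\section{A Frobenius horseshoe in odd characteristic}
This section constructs the isocrystals. Throughout, $p$ is an odd prime, $k$ is a finite field of characteristic $p$, $W=W(k)$, $W_m=W/p^m$ and $K=W[1/p]$. The absolute Frobenius is denoted by $F$. Let $C$ be a smooth projective geometrically connected curve over $k$, let $D$ be a set of $k$-points of even cardinality, and put $U=C\setminus D$. We assume that $\omega=\Omega^1(\log D)$ has positive degree. A lifting always means a lifting of the pair $(C,D)$, and connections and crystals are logarithmic along $D$. After enlarging $k$, we fix a line bundle $\kappa$ with an isomorphism $\kappa^2\cong\omega$. It extends uniquely to every lifting. A line bundle $L$ with an isomorphism $L^2\cong\sO$ is called \emph{quadratic}. It comes from an \'etale double cover, so it is canonically a crystal with $F^*L\cong L$.

We use the following facts from \cite[Ch.~I, \S2]{Mo1}. An \emph{oper} on a lifting $X$ over $W$ or $W_m$ is a flat bundle $(H,\nabla)$ of rank two with trivialized determinant, together with a subbundle $\Fil=\kappa$. It is required that the residues have determinant zero, and that the map $\Fil\to H/\Fil\otimes\omega$ induced by $\nabla$ is the given isomorphism $\kappa\cong\kappa^{-1}\otimes\omega$. Projectivization identifies opers with Mochizuki's indigenous bundles. All opers on $X$ have the same underlying filtered bundle, and their connections form a nonempty torsor under
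\[
H^0(X,\omega^2(-D))\subset \mathrm{Hom}(H/\Fil,\Fil\otimes\omega).
\]
Since $H^1(C,\omega^2(-D))=0$, an oper extends to any further lifting of $X$.

Over a field, a horizontal line subsheaf of an oper maps nontrivially to $\kappa^{-1}$, so it has negative degree. Thus opers are stable flat bundles. In particular, if a flat bundle over $W_m$ reduces to an oper, then its horizontal endomorphisms are scalars, and an automorphism of determinant one which is trivial modulo $p$ is trivial. Liftings of $(C,D)$ have no nontrivial automorphisms either, because $H^0(C,\omega^{-1})=0$.

\begin{definition}[{\cite[Ch.~II]{Mo1}}]
Let $P$ be an oper on $C$. Its $p$-curvature induces a map $\Fil\to H/\Fil\otimes F^*\omega$, that is, a section $\psi_P$ of $\omega^{p-1}$. We call $P$ \emph{ordinary nilpotent} if the $p$-curvature is nilpotent and the map
\begin{equation}\label{HW}
H^1(C,\omega^{-1})\to H^1(C,\omega^{-1}),\qquad \xi\mapsto\psi_P\,\xi^p
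\end{equation}
is bijective.
\end{definition}

Let $E=\kappa\oplus\kappa^{-1}$, with the Higgs field $\theta:\kappa\cong\kappa^{-1}\otimes\omega$. For a lifting $Y$ over $W_2$, write $C_Y^{-1}$ for the inverse Cartier transform \cite{OV,LSZ}. Mochizuki proves the following in \cite[Ch.~II, \S\S1--3]{Mo1}, in the language of FL-bundles. If $P$ is ordinary nilpotent, then after a finite extension of $k$ there are a lifting $Y_P$ over $W_2$, a quadratic line bundle $L_P$ and an isomorphism
\begin{equation}\label{FL}
C_{Y_P}^{-1}(E,\theta)\otimes L_P\cong (H,\nabla)
\end{equation}
of determinant one. In particular $N_P=F^*\kappa^{-1}\otimes L_P$ is a horizontal subbundle of $H$. The \emph{Hasse invariant} $h_P$ is the projection $N_P\to H/\Fil$, and $\psi_P$ is a nonzero constant multiple of $h_P^2$. The divisor of $h_P$ is reduced, is disjoint from $D$, and determines $P$.

Fix a finite set $\Sigma$ of ordinary nilpotent opers on $C$, with data \eqref{FL} defined over $k$. Let $S$ be the shift on $\Sigma^{\Z}$, given by $(Sb)_i=b_{i+1}$.

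\begin{theorem}\label{shift}
To each $b\in\Sigma^\Z$ one can attach rank two crystals $H_i=H_i(b)$ on $C/W$, for $i\in\Z$, with trivial determinant and nilpotent residues, and horizontal maps
\[
\Phi_i:F^*H_{i-1}\otimes L_{b_i}\to H_i
\]
of determinant $p$. Replacing $b$ by $Sb$ shifts the index $i$ by one, and the following hold.
\begin{enumerate}
\item The reduction of $H_i$ modulo $p$ is the flat bundle of $b_i$. The reduction of $\Phi_i$ has kernel $F^*\Fil\otimes L_{b_i}$ and image $N_{b_i}$.
\item The crystal $H_0(b)/p^m$ depends only on the $b_j$ with $|j|\leq m$.
\item $M(b):=H_0(b)[1/p]$ is an absolutely irreducible overconvergent isocrystal on $U$, with unipotent monodromy along $D$.
\item If $M(b)\cong M(b')\otimes L$ with $L$ quadratic, then $b=b'$.
\end{enumerate}
\end{theorem}

\begin{remark}
The map $\Phi_1$ gives
\begin{equation}\label{intertwine}
F^*M(b)\cong M(Sb)\otimes L_{b_1}.
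\end{equation}
The mechanism is that of Smale's horseshoe. Frobenius contracts the directions in which the oper varies, and it expands those in which the lifting of the curve varies. Lemma \ref{variation} makes both statements precise.
\end{remark}

We shall need the renormalized Frobenius pullback of \cite{Fa} and \cite[Ch.~III]{Mo1} in explicit form. Let $P=(H,\nabla,\Fil)$ be an oper on a formal lifting $X$ over $W$, and put $\widetilde H=p^{-1}\Fil+H$. Locally choose an \'etale coordinate $u$ whose zero locus is $D$, and put $\partial=u\,d/du$. The operators $\Delta_j=(p\nabla_\partial)^j/j!$ satisfy
\begin{equation}\label{Delta}
\Delta_j(p^{-1}v+w)=\frac{p^{j-1}}{j!}\,\nabla_\partial^j(v+pw)\qquad(v\in\Fil,\ w\in H,\ j\geq1).
\end{equation}
As $p$ is odd, $p^{j-1}/j!$ lies in $p\Z_p$ for $j\geq2$ and tends to zero. So the $\Delta_j$ preserve $\widetilde H$, and they vanish modulo $p$ for $j\geq2$. The reduction of $(\widetilde H,p\nabla)$ modulo $p$ is $(E,\theta)$.

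Let $X'$ be a second lifting. On the members of an affine cover, choose logarithmic liftings $\varphi_a:X'\to X$ of $F$ over the Frobenius of $W$. The lattice $\varphi_a^*\widetilde H\subset\varphi_a^*H[1/p]$ is stable under the connection, which is
\begin{equation}\label{connection}
\varphi_a^*s\longmapsto\varphi_a^*(\Delta_1s)\otimes p^{-1}\varphi_a^*(d\log u).
\end{equation}
On overlaps, put $\delta_{ac}=p^{-1}\log(\varphi_c^*u/\varphi_a^*u)$. This function is integral, so the Taylor isomorphisms
\begin{equation}\label{taylor}
\varepsilon_{ac}:\varphi_c^*s\longmapsto\sum_{j\geq0}\delta_{ac}^{\,j}\,\varphi_a^*(\Delta_js)
\end{equation}
preserve the lattices. We obtain a crystal $\sF(X,P)$ containing $F^*H$. Its residues are nilpotent, and we trivialize its determinant so that the inclusion of $F^*H$ has determinant $p$. Modulo $p$, the formulas \eqref{connection} and \eqref{taylor} are those defining $C_Y^{-1}(E,\theta)$ in \cite{LSZ}, for $Y=X\otimes W_2$. The reduction of $F^*H\to\sF(X,P)$ has kernel $F^*\Fil$ and image $F^*\kappa^{-1}$.

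\begin{lemma}\label{variation}
Let $m\geq1$. Let $(X,P)$ and $(X^1,P^1)$ be as above, with $X=X^1$ modulo $p^{m+1}$ and $P=P^1$ modulo $p^m$. Let $\xi\in H^1(C,\omega^{-1})$ be the difference between $X^1$ and $X$ modulo $p^{m+2}$. Evaluate $\sF(X,P)$ and $\sF(X^1,P^1)$ on a lifting $X'$.
\begin{enumerate}
\item The two flat bundles agree modulo $p^m$. If $\xi=0$, they agree modulo $p^{m+1}$.
\item Modulo $p^{m+1}$, the two vector bundles differ by the class of the cocycle $F^*(\theta(\xi_{ac}))$, where $(\xi_{ac})$ represents $\xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Modulo $p^{m+1}$ the two opers have the same filtered bundle, and $\nabla^1=\nabla+p^m\eta$ with $\eta(\Fil)=0$. The sheaf $\widetilde H$ is the cokernel of the map $\Fil\to\Fil\oplus H$, $v\mapsto(pv,-v)$. Hence $\widetilde H=\widetilde H^1$ modulo $p^{m+1}$. By \eqref{Delta}, the operators $\Delta_j$ also agree modulo $p^{m+1}$. For $j=1$ this holds because $\eta(v+pw)$ is divisible by $p$, and for $j\geq2$ because $p^{j-1}/j!$ is.

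Choose local isomorphisms $\iota_a:X\to X^1$ extending the identification modulo $p^{m+1}$. Then
\[
\iota_c^*(\iota_a^{-1})^*u\equiv u\,(1+p^{m+1}r_{ac})\pmod{p^{m+2}},
\]
and $\xi_{ac}=r_{ac}\partial$ represents $\xi$. If $\xi=0$, we can arrange that $r_{ac}=0$. For $X^1$ use the Frobenius liftings $\iota_a\varphi_a$ and the coordinate $(\iota_a^{-1})^*u$. The local connections \eqref{connection} then agree modulo $p^{m+1}$, and
\[
\delta^1_{ac}\equiv\delta_{ac}+p^m r_{ac}^{\,p}\pmod{p^{m+1}}.
\]
Since $\Delta_j\equiv0\pmod p$ for $j\geq2$, only the term $j=1$ of \eqref{taylor} changes. Therefore
\[
\varepsilon^1_{ac}\equiv\varepsilon_{ac}+p^mF^*(\theta(\xi_{ac}))\equiv\varepsilon_{ac}\bigl(1+p^mF^*(\theta(\xi_{ac}))\bigr)\pmod{p^{m+1}},
\]
where the second congruence uses $\theta^2=0$. Both assertions follow.
\end{proof}

Let $b\in\Sigma^\Z$. An \emph{orbit of level $m$} over $b$ consists, for every $i\in\Z$, of
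\begin{itemize}
\item a lifting $X_i$ of $Y_{b_{i+1}}$ to $W_{m+1}$;
\item an oper $P_i$ on $X_i\otimes W_m$ lifting $b_i$;
\item an isomorphism of flat bundles $\sF(X_i,P_i)\otimes L_{b_{i+1}}\cong P_{i+1}$ on $X_{i+1}\otimes W_m$, of determinant one and lifting \eqref{FL}.
\end{itemize}
Here $\sF(X_i,P_i)$ is formed with any extension of $(X_i,P_i)$ to $W$. By Lemma \ref{variation}(1), it is well defined modulo $p^m$. The data \eqref{FL} form an orbit of level one.

\begin{lemma}\label{orbit}
An orbit of level $m$ extends to an orbit of level $m+1$, uniquely up to unique isomorphism. The new pair $(X_i,P_i)$ depends only on the old data with indices $i-1$, $i$, $i+1$.
\end{lemma}

\begin{proof}
Fix $i$, and extend $(X_i,P_i)$ to a pair $(X,P)$ over $W$. Let $G$ be the value of the crystal $\sF(X,P)\otimes L_{b_{i+1}}$ on the $W_{m+1}$-curve $X_{i+1}$. It lifts the flat bundle of $P_{i+1}$. By Lemma \ref{variation}(1), it depends on the chosen extension only through $X\otimes W_{m+2}$.

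The obstruction to lifting the subbundle $\Fil$ of $P_{i+1}$ to $G$ lies in
\[
H^1(C,\mathcal Hom(\kappa,\kappa^{-1}))=H^1(C,\omega^{-1}).
\]
The choices of $X\otimes W_{m+2}$ form a torsor under the same group. Write $H$, $N$, $h$ for the bundle, the horizontal subbundle and the Hasse invariant of $b_{i+1}$. If the choice is changed by $\xi$, then by Lemma \ref{variation}(2) the obstruction changes, up to sign, by the class of
\[
\Fil\longrightarrow H/N\xrightarrow{\ \xi^p\ }N\longrightarrow H/\Fil .
\]
The last arrow is $h$ and the first is its dual, so this class is $\pm h^2\xi^p$. As \eqref{HW} is bijective, exactly one choice of $X\otimes W_{m+2}$ kills the obstruction. For this choice the lifted subbundle is unique, since $H^0(C,\omega^{-1})=0$, and it makes $G$ an oper.

Take this curve as the new $X_i$ and this oper as the new $P_{i+1}$, for all $i$ at once. The bundle $G$ does not depend on the way in which $P_i$ was extended, so we may compute it with the new $P_i$. Hence the new data form an orbit of level $m+1$. Every choice was forced, and the objects have no automorphisms. The last assertion is clear from the construction.
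\end{proof}

\begin{proof}[Proof of Theorem \ref{shift}]
Passing to the limit in Lemma \ref{orbit}, we get liftings $X_i$ over $W$ and opers $P_i$ on them. These are algebraic, because $C$ is a projective curve. Let $H_i$ be the crystal of $P_i$, and let $\Phi_i$ be the composite
\[
F^*H_{i-1}\otimes L_{b_i}\subset\sF(X_{i-1},P_{i-1})\otimes L_{b_i}\cong H_i .
\]
Compatibility with the shift follows from uniqueness. Assertion (1) follows from the description of $\sF$ modulo $p$, and (2) follows from Lemma \ref{orbit} by induction on $m$.

For every $m$, the isocrystal $M(b)$ is a quadratic twist of $F^{m*}H_{-m}[1/p]$. The solutions of the integral connection $H_{-m}$ at a generic point converge with radius at least $|p|^{1/(p-1)}$. Hence those of $M(b)$ converge with radius at least $|p|^{1/(p^m(p-1))}$ for every $m$, that is, with radius one. The generic radius is continuous on the boundary annuli at $D$ \cite{CD}, so $M(b)$ is overconvergent.

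By \cite[Theorem 6.4.5]{Ke1}, restriction to $U$ is an equivalence between convergent logarithmic isocrystals with nilpotent residues and overconvergent isocrystals with unipotent monodromy. A rank one subobject of $M(b)$ over an extension of $K$ would therefore give a horizontal line subsheaf of the generic fibre of $P_0$ with zero residues. This subsheaf would have degree zero, which contradicts the stability of opers. This proves (3).

Suppose that $M(b)\cong M(b')\otimes L$. By the same equivalence, the isomorphism extends logarithmically over $D$. After multiplying it by a power of $p$, we get a map $H_0(b)\to H_0(b')\otimes L$ which is nonzero modulo $p$. By stability, its reduction is an isomorphism. It respects the subbundles $\Fil$, as these are the maximal destabilizing subsheaves. Hence $L$ is a trivial line bundle and $b_0=b'_0$. Finally, $F^*$ is an autoequivalence of the category of overconvergent isocrystals \cite{Laz}. So \eqref{intertwine} shows that the hypothesis of (4) passes from $(b,b')$ to $(S^ib,S^ib')$ for all $i\in\Z$. Thus $b=b'$.
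\end{proof}

\section{Hecke eigenvalues are not traces of an algebraic cocycle}
We now apply Theorem \ref{shift} to Kontsevich's conjecture. Write $k=\F_q$ with $q=p^a$. We consider the two settings of the introduction of \cite{Ko}: either $C$ has genus $g\geq2$ and $D$ is empty, or $C=\PP^1$ and $D=\{0,1,t,\infty\}$. Fix embeddings of $\Qbar$ in $\Qbar_\ell$, where $\ell\neq p$, and in $\overline K$. Let $v$ be the valuation of $\overline K$ with $v(p)=1$.

Let $\Fr$ be the $q$-power Frobenius of $U$. Let $\Lambda_n$ be the set of isomorphism classes of irreducible rank two $\Qbar_\ell$-local systems on $U_{\overline k}$ which are fixed by $\Fr^n$ and have nontrivial unipotent monodromy at each point of $D$. Through the Langlands correspondence \cite{Laf}, the group $\Gal(\Qbar/\Q)$ acts on $\Lambda_n$ by conjugating Frobenius traces. This action commutes with that of $\Fr$.

An element $\rho\in\Lambda_n$ descends to $\F_{q^n}$. For $x\in U(k)$, let $\alpha,\beta$ be the eigenvalues of the $q^n$-Frobenius at $x$. The eigenvalue at $\rho$ of the Hecke operator $T_x^{(nm)}$ over $\F_{q^{nm}}$ is $\alpha^m+\beta^m$. A different normalization of the descent multiplies $\alpha$ and $\beta$ by a common factor. This will not matter, since we use only $\alpha/\beta$.

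\begin{conjecture}[{Kontsevich \cite[Conjectures 1 and 3]{Ko}}]\label{conj}
There are a variety $Z$ and a morphism $f:Z\to Z$ over $\Q$, and bijections $\Lambda_n\cong Z(\Qbar)^{f^n}$ compatible with the inclusions $\Lambda_n\subset\Lambda_{nm}$ and with the actions of $\Gal(\Qbar/\Q)\times\Z/n\Z$. Moreover, for $x\in U(k)$ there are a rank two vector bundle $\sE$ on $Z$ and an isomorphism $\gamma:f^*\sE\to\sE$ over $\Q$, such that the eigenvalue of $T_x^{(n)}$ at $z\in Z(\Qbar)^{f^n}$ is
\[
\tr\bigl(\gamma_z\circ\gamma_{f(z)}\circ\cdots\circ\gamma_{f^{n-1}(z)}\bigr).
\]
\end{conjecture}

Call $\rho\in\Lambda_n$ \emph{synchronous} if the inertia subgroup of $\Gal(\overline K/K)$ fixes $\rho$ and the Frobenius elements of $\Gal(\overline K/K)$ send $\rho$ to $\Fr^*\rho$. Such local systems give an obstruction to the conjecture. It is in the spirit of Serre's argument against a Weil cohomology with coefficients in $\Q_p$.

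\begin{lemma}\label{norm}
Let $K'/K$ be totally ramified of degree $e$. Suppose that Conjecture \ref{conj} holds for the point $x$, with $\Q$ replaced by a number field contained in $K'$. Then $e\,v(\alpha/\beta)\in n\Z$ for every synchronous $\rho\in\Lambda_n$.
\end{lemma}

\begin{proof}
Let $z$ be the periodic point corresponding to $\rho$, and let $K'_n/K'$ be the unramified extension of degree $n$. By equivariance, $z\in Z(K'_n)$ and $f(z)=\tau(z)$ for a generator $\tau$ of $\Gal(K'_n/K')$. Here $\tau$ is the Frobenius or its inverse, according to the convention for the action of $\Z/n\Z$. The composite
\[
\vartheta:\sE_z\xrightarrow{\ \tau\ }\sE_{\tau(z)}=\sE_{f(z)}\xrightarrow{\ \gamma_z\ }\sE_z
\]
is a $\tau$-semilinear automorphism of a two-dimensional $K'_n$-vector space. Since $f$ and $\gamma$ are defined over $K'$, we have
\[
\vartheta^n=\gamma_z\circ\gamma_{f(z)}\circ\cdots\circ\gamma_{f^{n-1}(z)} .
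\]
Thus $\tr(\vartheta^{nm})=\alpha^m+\beta^m$ for all $m\geq1$, and the eigenvalues of $\vartheta^n$ are $\alpha$ and $\beta$.

We may assume that $v(\alpha)\neq v(\beta)$. The characteristic polynomial of $\vartheta^n$ has coefficients in $K'$, because $\vartheta$ commutes with $\vartheta^n$. Its roots have different valuations, so they lie in $K'$. The two eigenlines are therefore stable under $\vartheta$. If $w$ spans one of them and $\vartheta w=cw$, then $\vartheta^nw=\mathrm{Nm}_{K'_n/K'}(c)\,w$. Hence $v(\alpha)$ and $v(\beta)$ lie in $\frac ne\Z$.
\end{proof}

The next lemma produces synchronous local systems with prescribed slopes. The computation at its end is of the kind used for partial Hasse invariants in \cite{GO}.

\begin{lemma}\label{slopes}
Let $P,Q\in\Sigma$ and $x\in U(k)$ satisfy $h_P(x)=0$ and $h_Q(x)\neq0$. Let $n$ be even and let $0\leq 2j<an$. Then there is a synchronous $\rho\in\Lambda_n$ whose Frobenius eigenvalues at $x$ satisfy $v(\alpha/\beta)=an-2j$.
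\end{lemma}

\begin{proof}
Put $d=an$. Let $b$ be the sequence of period $d$ with
\[
b_1=\dots=b_{2j}=P,\qquad b_{2j+1}=\dots=b_d=Q .
\]
Both opers occur an even number of times in a period, so the product of the $L_{b_i}$ over a period is trivial. The composite of $\Phi_1,\dots,\Phi_d$ is therefore an isomorphism
\[
\Phi:(\Fr^n)^*M(b)\to M(b)
\]
of determinant $q^n$. After base change to $\F_{q^n}$, the pair $(M(b),\Phi)$ is an overconvergent $F$-isocrystal. It stays irreducible over every finite extension, by Theorem \ref{shift}(3).

By the Langlands correspondence for isocrystals \cite{Abe} together with \cite{Laf}, its Frobenius traces are algebraic and are those of an $\ell$-adic local system on $U_{\F_{q^n}}$. Passing to such a companion preserves irreducibility and unipotence of the local monodromy \cite[\S\S2--3]{Ke2}. So the restriction $\rho$ of this local system to $U_{\overline k}$ is irreducible and has unipotent local monodromy. In the case of four points, this monodromy is nontrivial at each of them. Otherwise the middle extension of $\rho$ to $\PP^1$ would have Euler characteristic at least $4-3>0$, which irreducibility forbids. Thus $\rho\in\Lambda_n$.

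For $y\in U(\F_{q^{nm}})$, the Frobenius trace $\lambda(y)$ at $y$ is the trace of $\Phi^m$ on the fibre of $H_0(b)$ at $y$. It lies in $W(\F_{q^{nm}})$, so it is fixed by inertia. Both $H_0(b)$ and $\Phi$ are defined over $k$. By transport of structure, the $q$-Frobenius automorphism of $W(\overline k)$ sends $\lambda(y)$ to $\lambda(\Fr(y))$. Hence $\rho$ is synchronous.

It remains to compute at $x$. After trivializing the fibres of the $L_{b_i}$, we regard the $\Phi_i$ as semilinear maps between free $W$-modules of rank two. Each has a determinant of valuation one. By Theorem \ref{shift}(1),
\begin{equation}\label{junction}
\Phi_{i+1}\Phi_i\equiv0\pmod p\quad\Longleftrightarrow\quad h_{b_i}(x)=0 .
\end{equation}
So for $1\leq i\leq2j$, the product $\Phi_{i+1}\Phi_i$ is $p$ times a bijection. Grouping the factors in pairs from the right, and then from the left, we find
\[
\Psi:=p^{-j}\,\Phi_{2j+1}\cdots\Phi_1=\Phi_{2j+1}B=B'\Phi_1
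\]
with $B$ and $B'$ bijective. Modulo $p$, the map $\Psi$ thus has rank one, with the image of $\Phi_{2j+1}$ and the kernel of $\Phi_1$. By \eqref{junction} for $2j+1\leq i\leq d$, the reduction of $\Phi_d\cdots\Phi_{2j+2}\Psi$ is not nilpotent. Hence $p^{-j}\Phi$ has a unit eigenvalue at $x$. The eigenvalues of $\Phi$ at $x$ therefore have valuations $j$ and $d-j$.
\end{proof}

\begin{theorem}\label{main}
Let $p$ be an odd prime. In each of the following cases, Conjecture \ref{conj} is false for $(C,D,x)$ over every finite field of definition, and it remains false when $\Q$ is replaced by any number field.
\begin{enumerate}
\item $C=\PP^1$ and $D=\{0,1,x^2,\infty\}$, for all but finitely many $x\in\overline\F_p$. One may take any $x\notin\F_3$ if $p=3$, and $x=2$ if $p=5$.
\item $D$ is empty, $C$ belongs to a certain dense open subset of the moduli space of curves of genus $g\geq2$ over $\overline\F_p$, and $x$ is a suitable point of $C$.
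\end{enumerate}
\end{theorem}

\begin{proof}
We claim that it is enough to find ordinary nilpotent opers $P,Q$ over $\overline k$ with $h_P(x)=0$ and $h_Q(x)\neq0$. Indeed, the conjecture over $k$ implies the conjecture over each finite extension, with $f$ and $\gamma$ replaced by iterates. So we may enlarge $k$ until $P$, $Q$ and their data \eqref{FL} are defined over $k$, and the given number field lies in a totally ramified extension of $K$, say of degree $e$. Apply Lemma \ref{slopes} with $j=1$ and an even $n>2e$. Lemma \ref{norm} then shows that $n$ divides $e(an-2)$, and hence $2e$. This is a contradiction, and the claim follows.

\smallskip
Case 1: four points on the line. Put $t=x^2$ and $A=z(z-1)(z-t)$, where $z$ is the affine coordinate. In the frame $(A\,d/dz)^{1/2}$ of $\kappa^{-1}$, the opers are the equations
\[
Ty=sy,\qquad\text{where } Ty=(Ay')'+zy\ \text{ and }\ s\in\overline k .
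\]
The operator $T$ preserves the space $V=H^0(\PP^1,\kappa^{p-1})$ of polynomials of degree less than $p$. In the basis $w_i=(z/x)^i$, $0\leq i<p$, it is given by
\begin{equation}\label{tridiagonal}
Tw_i=x(i+1)^2\,w_{i+1}-(1+x^2)\,i(i+1)\,w_i+x\,i^2\,w_{i-1}.
\end{equation}
This matrix commutes with the involution $J:w_i\mapsto w_{p-1-i}$. At $x=0$ it is diagonal, and the entries $-i(i+1)$ with $0\leq i\leq(p-1)/2$ are distinct. So for all but finitely many $x$, the operator $T$ has distinct eigenvalues on each eigenspace of $J$. For $x\neq0$ the entries next to the diagonal are nonzero, so every eigenspace of $T$ is a line. It follows that $T$ has $p$ distinct eigenvalues for all but finitely many $x$. Its characteristic polynomial is $s(s-1)(s-x^2)$ for $p=3$, and $s(s^2+1)(s^2+3)$ for $p=5$ and $x=2$. Thus the eigenvalues are distinct in the stated examples too.

Assume that the eigenvalues are distinct, and let $h\in V$ be an eigenvector, with eigenvalue $s$. By the indicial equations, the order of the section $h$ is congruent modulo $p$ to $0$ at the points of $D$, and to $0$ or $1$ elsewhere. As $h$ has only $p-1$ zeros, they are simple and lie outside $D$. The first jet of $h$ is therefore a nowhere vanishing horizontal map from $F^*\kappa^{-1}$ to the oper with parameter $s$. The $p$-curvature of this oper factors through a map $F^*\kappa\to F^*\kappa^{-1}\otimes F^*\omega$, which is a constant. At a point of $D$ with residue $R$, the $p$-curvature is $R^p-R=-R\neq0$, so the constant is nonzero. Thus the $p$-curvature is nilpotent, and $\psi$ is a nonzero multiple of $h^2$.

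Let $\langle y_1,y_2\rangle$ be the coefficient of $z^{p-1}$ in $y_1y_2$. The line $H^1(\PP^1,\omega^{-1})$ is spanned by the class of $z^{-1}$, so \eqref{HW} is bijective exactly when $\langle h,h\rangle\neq0$. This form is nondegenerate on $V$. The operator $T$ is self-adjoint for it, since a derivative has no term in $z^{p-1}$. The eigenvectors of $T$ therefore give an orthogonal basis, and $\langle h,h\rangle\neq0$. We have found $p$ ordinary nilpotent opers, whose Hasse invariants are the eigenvectors of $T$.

Each eigenvector satisfies $Jh=\pm h$, that is, $h(xy)=\pm y^{p-1}h(x/y)$, and both signs occur. For the minus sign, $h(x)=0$. For the plus sign, differentiation at $y=1$ gives $2xh'(x)=-h(x)$. As the zeros of $h$ are simple, this forces $h(x)\neq0$. This provides $P$ and $Q$.

\smallskip
Case 2: projective curves. Indigenous bundles, their sections $\psi$ and the map \eqref{HW} are defined on all pointed stable curves, with no choice of $\kappa$. We use two results of Mochizuki. First, indigenous bundles on the pointed components of the normalization of a stable curve glue to an indigenous bundle on that curve \cite[Ch.~I, \S2]{Mo1}. Second, the indigenous bundles with nilpotent $p$-curvature form a finite flat cover of $\overline{\mathcal M}_{g,r}$ of degree $p^{3g-3+r}$, which is \'etale exactly where \eqref{HW} is bijective \cite[Ch.~II, \S\S2--3]{Mo1}.

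Choose a stable curve $C_0$ of genus $g$ whose normalization consists of $2g-4$ three-pointed lines and one four-pointed line as in Case 1. Each three-pointed line carries a nilpotent indigenous bundle, and $H^1(\omega^{-1})=0$ on it. Gluing these with the opers of Case 1 gives $p$ nilpotent indigenous bundles on $C_0$. For each of them, the map \eqref{HW} acts on the exact sequence
\[
0\to\bigoplus_{\text{nodes }y}\omega^{-1}|_y\to H^1(C_0,\omega^{-1})\to\bigoplus_{C'}H^1(C',\omega^{-1})\to0,
\]
where $C'$ runs over the components of the normalization. It is bijective on the right by Case 1. At a marked point of $C'$ the $p$-curvature is minus the residue, which induces an isomorphism from $\Fil$ to $H/\Fil$. So $\psi$ does not vanish at the nodes, and the map is bijective on the left as well.

The cover is thus \'etale at $p$ distinct points above $C_0$. Consequently every curve $C$ in a dense open subset of $\mathcal M_g$ carries at least $p$ ordinary nilpotent opers. Take two of them, $P$ and $Q$. The divisors of $h_P$ and $h_Q$ are reduced, distinct and of the same degree. Hence there is a point $x$ with $h_P(x)=0$ and $h_Q(x)\neq0$.
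\end{proof}

Litt \cite[\S1.1]{Li} proved that, for $\ell\neq p$, the semisimple $\ell$-adic local systems of given rank on $U_{\overline k}$ which are fixed by some power of Frobenius have no limit point. He deduced that only finitely many tame ones have coefficients in a given finite extension of $\Q_\ell$. Both statements fail for isocrystals.

\begin{corollary}
Let $(C,D)$ be as in Theorem \ref{main}, and let $k$ be a sufficiently large finite field of definition. Then there is an infinite set of pairwise non-isomorphic, absolutely irreducible overconvergent isocrystals of rank two on $U$, with coefficients in $K$, trivial determinant and unipotent local monodromy, each of which is fixed by a power of $F^*$. For every member $M$ of this set and every $m\geq1$, there is another member which has a lattice isomorphic modulo $p^m$ to a lattice of $M$.
\end{corollary}

\begin{proof}
By the proof of Theorem \ref{main}, we may take $\Sigma$ with at least two elements. Consider the isocrystals $M(b)$ with $b$ periodic. If $b$ has period $d$, then $F^{2d*}M(b)\cong M(b)$ by \eqref{intertwine}. They are absolutely irreducible and pairwise non-isomorphic by Theorem \ref{shift}(3) and (4). Given $b$ and $m$, choose a periodic $b'\neq b$ with $b'_j=b_j$ for $|j|\leq m$, and apply Theorem \ref{shift}(2).
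\end{proof}

\end{document}
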